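\documentclass[12pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{remark}[definition]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmAp}{Theorem A$^\prime$}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent$\square$ \textit{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\title{Infinite rank for area preserving flows on surfaces}
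\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a smooth area-preserving flow on a closed orientable surface whose set of fixed points is finite and non-empty, and whose saddles are non-degenerate or analytic. We prove that no ergodic component of a quasi-minimal domain, and no non-trivial factor of such a component, is of local rank one. In particular, these flows have infinite rank. The mixing ones are moreover disjoint from all flows of finite rank. No Diophantine condition is imposed.
\end{abstract}

\tableofcontents

\section{Introduction}

Area-preserving flows on closed orientable surfaces have zero entropy, and their Poincar\'e maps are interval exchange transformations (IETs). A single saddle can nevertheless make such a flow very different from its Poincar\'e map. Orbits passing the saddle at different distances are delayed by different amounts, and the resulting shear is a source of mixing. IETs are never mixing by a theorem of Katok, \cite{Kat}, whereas Kochergin, \cite{Koch}, found mixing flows with degenerate saddles in every positive genus.

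When the saddles are non-degenerate, the return time has logarithmic singularities and the picture depends on their symmetry. Asymmetric singularities typically produce mixing, as shown by Sinai and Khanin, \cite{SK}, on the torus and by Ulcigrai, \cite{U07}, and Ravotti, \cite{Rav}, in higher genus. Symmetric singularities arise for minimal flows with simple saddles. Such flows are typically weakly mixing, \cite{U09}, not mixing, \cite{U11}, and of singular spectrum, \cite{FKU}, although Chaika and Wright, \cite{ChW}, constructed a mixing one. Recently Kanigowski, Okunev and Zelada, \cite{KOZ}, proved weak mixing without any genericity assumption on the underlying IET.

This paper concerns the \emph{rank} of these flows. A system has finite rank if it can be approximated by a bounded number of Rokhlin towers. It has \emph{local rank one} if a fixed positive portion of the space can be approximated by a single tower, which is a weaker requirement. We refer to \cite{Fer} for a survey. Linear flows on tori have rank one, and ergodic IETs have finite rank. Shear does not by itself rule out rank one: Fayad, \cite{Fay}, built differentiable flows in dimension three which are both mixing and of rank one. It is therefore natural to ask whether a surface flow with saddles can have finite rank, or at least local rank one.

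The answers known to us concern special flows over circle rotations. Kanigowski, \cite{Kan}, showed that for almost every rotation, a roof function with one asymmetric logarithmic singularity or one power singularity gives a flow which is not of local rank one. His proof shows that the orbit growth is superlinear, while local rank one allows only linear growth along a subsequence. For some strongly degenerate saddles the conclusion also follows from the countable Lebesgue spectrum found in \cite{FFK}. Kanigowski and Solomko, \cite{KS}, excluded local rank one for von Neumann flows with one jump, over every irrational rotation.

Neither orbit growth nor a Lebesgue spectral component seems able to settle the general case. For symmetric singularities the spectrum is typically singular, and the cancellations behind \cite{U11} keep the shear linear along a subsequence. We are not aware of any previous result on the rank of minimal flows with simple saddles. Our main result answers the question for every genus and every IET. Following \cite{KOZ}, we call a saddle \emph{analytic} if the flow is analytic near it in some smooth area-preserving chart.

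\begin{thmA}
Let $(\phi_t)$ be a $C^\infty$ area-preserving flow on a compact, connected, orientable surface. Assume that its set of fixed points is finite and non-empty, and that each saddle is non-degenerate or analytic. Equip $(\phi_t)$ with any ergodic component of the area on a quasi-minimal domain. Then no non-trivial factor of this flow is of local rank one. Moreover, no map $\phi_t$, $t\neq0$, is of local rank one. In particular, the flow and all these maps have infinite rank.
\end{thmA}

\noindent For mixing flows, the absence of common factors can be improved to disjointness in the sense of Furstenberg.

\begin{thmB}
In the setting of Theorem A, suppose that the flow is mixing. Then it is disjoint from every ergodic flow of local rank one, and each $\phi_t$, $t>0$, is disjoint from every ergodic automorphism of local rank one.
\end{thmB}

\noindent For example, these flows are disjoint from all mixing flows of rank one. Both theorems will be deduced from a statement about special flows.

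\begin{thmAp}
Let $T:[0,1)\to[0,1)$ be a minimal right-continuous IET, and let $\mu$ be an ergodic $T$-invariant probability measure which is absolutely continuous with respect to Lebesgue measure. Let $f$ be an integrable function with $\inf f>0$. Suppose that there is a finite non-empty set $\cA\subset(0,1)$ such that
\begin{enumerate}
\item[(i)] $T$ is continuous and $f$ is $C^2$ on $(0,1)\setminus\cA$;
\item[(ii)] for some $B,C>0$ and all $x\in(0,1)\setminus\cA$,
\begin{equation}\label{e:growth}
f''(x)\ge \frac{C}{\dist(x,\cA)^2}-B.
\end{equation}
\end{enumerate}
Let $(\psi_t)$ be a non-trivial ergodic flow of local rank one. Then no ergodic joining of the special flow $T^f$ with $(\psi_t)$ has finite fibers over $T^f$.
\end{thmAp}

\begin{remark}
Condition \eqref{e:growth} is taken from \cite{KOZ}, where it is verified for analytic saddles. We do not know whether mixing can be dropped from Theorem B. Our argument also leaves open whether these flows can be of funny rank one, that is, approximated by towers indexed by arbitrary finite sets of times.
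\end{remark}

\paragraph{Outline of the proof of Theorem A.}
Sections \ref{s:rank} and \ref{s:flows} reduce Theorems A and B to Theorem A$^\prime$. In Section \ref{s:sums} we study the Birkhoff sums of $f$. They are strongly convex on their intervals of smoothness. Convexity of this kind is the mechanism behind weak mixing in \cite{U09} and \cite{KOZ}. We draw two consequences from it: level sets of Birkhoff sums are small, and near most points a Birkhoff sum is almost linear on the scale at which it varies by a small fixed amount $\eta$.

The first consequence shows that $(\psi_t)$ has no partial rigidity (Section \ref{s:rigidity}). Hence the orbit segment which describes a tower cannot resemble any long shift of itself, even on a small portion of its length.

In Section \ref{s:main} we attach to a typical point $x$ of the tower a median scale $r$: a horizontal displacement by $r$ produces a shear at most of order $\eta$ for half of the times, and is too large to do so for the other half. The first half of the times forces all points of the tower within distance $r$ of $x$ to sit at essentially the same height. The second half then confines these points to a set of relative measure $O(\delta/\eta)$, where $\delta$ is the precision of the tower. Since $\delta$ is arbitrarily small and $\eta$ is fixed, the tower has small measure. The size of $r$ is never estimated, and this is why neither renormalization nor superlinear growth is needed.

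\section{Background on rank and joinings}\label{s:rank}

All flows and automorphisms below preserve a probability measure on a standard Borel space. A flow is \emph{non-trivial} if this measure is not a point mass. Every flow is isomorphic to a continuous flow on a compact metric space, and we use such models freely. Lebesgue measure is denoted by $|\cdot|$.

\subsection{Local rank one}

An automorphism $S$ of $(Y,\nu_0)$ is of \emph{local rank one} if there are $\beta>0$ and Rokhlin towers $E_j,SE_j,\dots,S^{q_j-1}E_j$ of measure at least $\beta$, with $q_j\to\infty$, such that
\[
\frac1{q_j}\sum_{l<q_j}\Var_{\nu_0(\cdot|E_j)}(G\circ S^l)\longrightarrow0
\]
for every bounded measurable $G$. In words, every function is eventually almost constant on most levels. For flows it is convenient to allow the levels to overlap.

\begin{definition}\label{d:rank}
Let $(\psi_t)$ be a flow on $(Z,\nu)$. A probability measure $m$ on $Z$ is a \emph{$\beta$-tower of height $H$} if
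\begin{equation}\label{e:tower}
\frac1H\int_0^H(\psi_t)_*m\,dt\le\frac{\nu}{\beta}.
\end{equation}
The flow is of \emph{local rank one} if, for some $\beta>0$, there are $\beta$-towers $m_j$ of heights $H_j\to\infty$ such that, for every bounded measurable $G$,
\begin{equation}\label{e:mono}
\frac1{H_j}\int_0^{H_j}\Var_{m_j}(G\circ\psi_t)\,dt\longrightarrow0.
\end{equation}
\end{definition}

The normalized transverse measure on the base of a Rokhlin tower of measure at least $\beta$ satisfies \eqref{e:tower}. Thus every flow of local rank one in the usual sense (see \cite[Section 2.3]{Kan}) satisfies Definition \ref{d:rank}. A system of finite rank is of local rank one, as one sees by keeping the largest of its towers.

\begin{lemma}\label{l:basic}
\begin{enumerate}
\item[(a)] If $\psi_{t_0}$ is of local rank one for some $t_0>0$, then so is the flow $(\psi_t)$.
\item[(b)] If an automorphism is of local rank one, then so is its suspension with constant roof $t_0$.
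\item[(c)] Let $(\psi_t)$ be a continuous flow on a compact metric space $(Z,d)$, and let $m_j$, $H_j$ be as in Definition \ref{d:rank}. Then there are orbits $W_j(t)=\psi_tw_j$ such that
\begin{equation}\label{e:error}
e_j:=\frac1{H_j}\int_0^{H_j}\!\!\int d(\psi_tz,W_j(t))\,dm_j(z)\,dt\longrightarrow0.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) take $m_j=\nu(\cdot|E_j)$, and in (b) take the copy of $\nu_0(\cdot|E_j)$ at height zero. In both cases put $H_j=t_0q_j$ and write $t=lt_0+u$ with $0\le u<t_0$. The discrete versions of \eqref{e:tower} and \eqref{e:mono} hold for each fixed $u$. Integrate them in $u$ and use dominated convergence.

For (c), let $z_1,\dots,z_L$ be an $\eps$-net in $Z$. Then
\[
d(z,z')\le2\eps+\sum_{l\le L}|d(z,z_l)-d(z',z_l)|.
\]
Applying \eqref{e:mono} to the functions $d(\cdot,z_l)$, we see that the average of $d(\psi_tz,\psi_tz')$ over $t\in[0,H_j]$ and $m_j\otimes m_j$ tends to zero. Choose $z'=w_j$ by Fubini's theorem.
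\end{proof}

\subsection{Joinings with finite fibers}

A \emph{joining} of flows on $(X,\mu)$ and $(Z,\nu)$ is an invariant measure $\rho$ on $X\times Z$ with marginals $\mu$ and $\nu$. We write $\rho_p$ for its conditional measure on $Z$ given $p\in X$, and $\rho^z$ for its conditional measure on $X$ given $z\in Z$. The flows are \emph{disjoint} if $\mu\otimes\nu$ is their only joining. For ergodic flows it suffices to check this for ergodic joinings.

We say that $\rho$ has \emph{finite fibers over $X$} if almost every $\rho_p$ is finitely supported. If $\rho$ is ergodic, the number of atoms is then almost surely constant. A factor map of an ergodic flow defines an ergodic joining with one atom in each fiber.

\begin{proposition}\label{p:mixing}
Let $(\phi_t)$ be a mixing flow on $(X,\mu)$ and let $(\psi_t)$ be an ergodic flow of local rank one on $(Z,\nu)$. Then every ergodic joining other than $\mu\otimes\nu$ has finite fibers over $X$.
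\end{proposition}

This is a variant of the results on self-joinings due to King, \cite{King}, King and Thouvenot, \cite{KT}, and Ryzhikov, \cite{Ryz}; see also \cite{JRR}. In our version, mixing and local rank one are assumed for two different flows. A proof by their method is given in Appendix \ref{a:mixing}.

\section{Background on smooth area preserving flows}\label{s:flows}

Let $(\phi_t)$ be as in Theorem A. The surface splits into finitely many invariant domains, each of which is either filled by periodic orbits or quasi-minimal; see \cite[Section 3]{KOZ}. The area on a quasi-minimal domain has finitely many ergodic components, because a minimal IET has finitely many ergodic measures. Each component is therefore absolutely continuous.

For $T$, $\mu$ and $f$ as in Theorem A$^\prime$, put
\[
f_n=\sum_{i=0}^{n-1}f\circ T^i,\qquad \bar f=\int f\,d\mu.
\]
The special flow $T^f$ acts on $\{(x,s):0\le s<f(x)\}$ and preserves $\mu^f=\bar f^{-1}\mu\otimes ds$. For $t\ge0$ it is given by
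\[
T^f_t(x,s)=(T^nx,\ s+t-f_n(x)),\qquad\text{where } f_n(x)\le s+t<f_{n+1}(x).
\]

\begin{theorem}[{\cite[Theorem 4.1 and Lemma 5.10]{KOZ}}]\label{t:rep}
On each quasi-minimal domain, $(\phi_t)$ with the area measure is isomorphic to a special flow over a minimal IET $T$ with Lebesgue measure, under a roof function $f$, where $T$ and $f$ satisfy the assumptions of Theorem A$^\prime$.
\end{theorem}

Here $f$ is the return time to a compact transversal, so it is integrable and bounded away from zero. Lemma 5.10 of \cite{KOZ} is stated for analytic saddles, and non-degenerate saddles are handled by the same proof. Indeed, on each side of a point of $\cA$, the function $f$ is a smooth function plus finitely many times of passage near saddles. It suffices that each passage time has second derivative at least a constant times $h^{-2}$ for small $h$, where $h$ is the distance to that point. For a non-degenerate saddle this is classical: the passage time is $-a(h)\log h+b(h)$, with $a,b$ smooth and $a(0)>0$.

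\begin{proof}[Proof of Theorems A and B, assuming Theorem A$^\prime$]
By Theorem \ref{t:rep}, our flow is a special flow as in Theorem A$^\prime$. A factor gives a joining with finite fibers, so no non-trivial factor is of local rank one. The claim about $\phi_t$ follows from Lemma \ref{l:basic}(a), since an automorphism and its inverse have the same towers.

If the flow is mixing, Proposition \ref{p:mixing} and Theorem A$^\prime$ show that it is disjoint from every ergodic flow of local rank one. Finally, let $\rho$ be a joining of $\phi_t$ with an ergodic automorphism $S$ of local rank one. Then
\[
\frac1t\int_0^t\big((\phi_u\times\mathrm{id})_*\rho\big)\otimes\delta_u\,du
\]
is a joining of the flow with the suspension of $S$ with roof $t$. By Lemma \ref{l:basic}(b) it is the product measure. Hence so is $\rho$.
\end{proof}

\section{Birkhoff sums of the roof function}\label{s:sums}

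From now on $T$, $\mu$, $f$ and $\cA$ are as in Theorem A$^\prime$. After a linear change of time we may assume that $f\ge1$. The density of $\mu$ is $T$-invariant, hence constant $\mu$-almost everywhere. Thus there is $C_\mu$ such that $\mu(A)\le C_\mu|A|$ for all Borel sets $A$.

\subsection{Results}

An \emph{$n$-cell} is a connected component of $(0,1)\setminus\bigcup_{0\le i<n}T^{-i}\cA$. On an $n$-cell, the maps $T^i$, $0\le i\le n$, are translations and $f_n$ is $C^2$. Let $\ell_n$ be the largest length of an $n$-cell.

\begin{lemma}\label{l:convex}
We have $\ell_n\to0$. Moreover, there are $c>0$ and $n_0\ge1$ such that $f_n''\ge c|I|^{-2}$ on every $n$-cell $I$ with $n\ge n_0$.
\end{lemma}

A bound of this form is obtained in \cite[Sections 6--7]{KOZ} on selected towers. We need it on all cells, and we derive it from their device of inducing on an interval whose endpoints lie on singular orbits.

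The next lemma is uniform in $\tau$.

\begin{lemma}\label{l:level}
For each $M\ge1$ there is $C_M$ with the following property. Let $\tau\in\R$ and $0<\delta\le1$. For each $n\ge n_0$ and each $n$-cell $I$, let $\Delta_{n,I}\subset[\tau-M,\tau+M]$ be an interval of length $\delta$. Then
\[
\sum_{n\ge n_0}\sum_I\big|\{x\in I: f_n(x)\in\Delta_{n,I}\}\big|\le C_M\,\delta^{1/3}.
\]
\end{lemma}

Given $\eta\in(0,1)$ and a point $x$ of an $n$-cell with $f_n'(x)\ne0$, put
\[
r_n(x)=\frac{\eta}{|f_n'(x)|}.
\]
We call $x$ \emph{$(n,\eta)$-regular} if the interval $[x-r_n(x),x+r_n(x)]$ lies in the $n$-cell of $x$, and $\frac12\le f_n'(y)/f_n'(x)\le2$ for all $y$ in this interval. In that case $r_n(x)\le\ell_n/2$, and
\begin{equation}\label{e:linear}
\frac\eta2\cdot\frac{|y-x|}{r_n(x)}\le|f_n(y)-f_n(x)|\le2\eta\cdot\frac{|y-x|}{r_n(x)}
\qquad\text{whenever }|y-x|\le r_n(x).
\end{equation}

\begin{lemma}\label{l:regular}
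For $n\ge n_0$, the set of points which are not $(n,\eta)$-regular has Lebesgue measure at most $(8+2/c)\sqrt\eta$.
\end{lemma}

\subsection{The proof of Lemma \ref{l:convex}}

\begin{proof}
\step{Cells are short.} Suppose that an open interval $J$ misses $\bigcup_{i\ge0}T^{-i}\cA$. By recurrence, $T^nJ$ meets $J$ for some $n\ge1$. The map $T^n$ is a translation on each of the intervals $T^{ln}J$, $l\ge0$. Consecutive ones overlap, so the translation is the same for all $l$. It must be zero because $[0,1)$ is bounded, and this contradicts minimality. Hence $\bigcup_{i\ge0}T^{-i}\cA$ is dense and $\ell_n\to0$.

\step{Endpoints of cells.} Put $g_n(x)=\sum_{i<n}\dist(T^ix,\cA)^{-2}$. Let $y\in(0,1)$ be an endpoint of the $n$-cell of $x$, and let $i<n$ be least with $T^iy\in\cA$. Then $x$ and $y$ lie in the same $i$-cell, so $|T^ix-T^iy|=|x-y|$. Therefore
\begin{equation}\label{e:endpoint}
g_n(x)\ge|x-y|^{-2}.
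\end{equation}
For $n\ge1$ every $n$-cell $I$ has an endpoint in $(0,1)$, so $g_n\ge|I|^{-2}$ on $I$.

Put $L=2B/C$. We will show that $g_n\ge Ln$ on all $n$-cells, for large $n$. Then \eqref{e:growth} gives
\[
f_n''\ge Cg_n-Bn\ge\frac C2g_n\ge\frac C2|I|^{-2},
\]
as required.

\step{The bound $g_n\ge Ln$.} Fix $a\in\cA$. Let $q\ge1$ be the first time at which $T^qa\in(a,a+\frac1{2L})$, and put $b=T^qa$. Then $T^ia\notin(a,b)$ for $0<i<q$.

Let $x\in(a,b)$ be a point whose forward orbit avoids $\cA$, and let $R$ be its first return time to $(a,b)$. Let $P$ be the intersection of $(a,b)$ with the $R$-cell of $x$. We claim that $T^iP$ misses $(a,b)$ for $0<i<R$. The open interval $T^iP$ does not contain $a$, and it contains the point $T^ix\notin(a,b)$. So if it meets $(a,b)$, it contains $b$; say $T^iy=T^qa$ with $y\in P$. If $i\ge q$, then $T^{i-q}y=a$, which is impossible in an $R$-cell. If $i<q$, then $T^{q-i}a=y\in(a,b)$, contrary to the choice of $q$. This proves the claim.

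It follows that $P,TP,\dots,T^{R-1}P$ are disjoint, so $R|P|\le1$. Since $a\in\cA$, the left endpoint of $P$ is an endpoint of the $R$-cell of $x$. By \eqref{e:endpoint},
\[
g_R(x)\ge|P|^{-2}\ge\frac{R}{|P|}\ge2LR.
\]

As $T$ is a minimal IET, the Rokhlin towers over $[a,b)$ have bounded heights and fill $[0,1)$; see \cite[Chapter 5]{CFS}. So there is $R_0$ such that every orbit visits $[a,b)$ in any $R_0$ consecutive steps. Cutting an orbit which avoids $\cA$ at its visits to $(a,b)$, we get $g_n\ge2L(n-2R_0)\ge Ln$ for $n\ge4R_0$. This holds outside a countable set, hence on all $n$-cells by continuity.
\end{proof}

\subsection{The proofs of Lemmas \ref{l:level} and \ref{l:regular}}

\begin{proof}[Proof of Lemma \ref{l:level}]
Put $\gamma=\delta^{2/3}$. Consider a pair $(n,I)$ for which the set in question is non-empty. Let $y$ be the left endpoint of $\Delta_{n,I}$, and let $u=\inf_If_n$.

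Suppose first that $y\le u+\gamma$. Our set lies in the interval $\{x\in I:f_n(x)\le u+2\gamma\}$. On an interval of length $l$ inside $I$, the oscillation of $f_n$ is at least $c|I|^{-2}l^2/8$. So our set has measure at most
\[
4\sqrt{\gamma/c}\,|I|=4c^{-1/2}\delta^{1/3}|I|.
\]
In this case $u\in[\tau-M-1,\tau+M]$. For a fixed $x$, the infimum of $f_n$ over the $n$-cell of $x$ grows by at least $1$ when $n$ grows by $1$, because cells are nested and $f\ge1$. Hence each $x$ belongs to at most $2M+2$ of the cells considered here, and their total length is at most $2M+2$.

Suppose now that $y>u+\gamma$. Since $f_n$ is convex on $I$, the function $V(v)=|\{x\in I:f_n(x)\le v\}|$ is concave on $(u,\infty)$. Thus our set has measure
\begin{align*}
V(y+\delta)-V(y)&\le\frac\delta\gamma\big(V(y)-V(y-\gamma)\big)\\
&\le\delta^{1/3}\big|\{x\in I:f_n(x)\in[\tau-M-1,\tau+M]\}\big|.
\end{align*}
Again each $x$ is counted for at most $2M+2$ values of $n$. The lemma follows with $C_M=(2M+2)(1+4c^{-1/2})$.
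\end{proof}

\begin{proof}[Proof of Lemma \ref{l:regular}]
Fix an $n$-cell $I$. By Lemma \ref{l:convex}, the part of $I$ where $|f_n'|<\sqrt\eta/|I|$ has length at most $2\sqrt\eta\,|I|/c$. The rest of $I$ is the union of the intervals
\[
I_j^\pm=\Big\{x\in I:\ 2^j\frac{\sqrt\eta}{|I|}\le\pm f_n'(x)<2^{j+1}\frac{\sqrt\eta}{|I|}\Big\},\qquad j\ge0.
\]
On $I_j^\pm$ we have $r_n(x)\le2^{-j}\sqrt\eta\,|I|$. So a point of $I_j^\pm$ is regular unless it is within $2^{-j}\sqrt\eta\,|I|$ of an endpoint of $I_j^\pm$. These exceptional points have total measure at most $8\sqrt\eta\,|I|$. Now sum over $I$.
\end{proof}

\section{Absence of partial rigidity}\label{s:rigidity}

In this section and the next, $(\psi_t)$ is a continuous flow on a compact metric space $(Z,d)$, and $\nu$ is an ergodic invariant measure which is not a point mass. We fix an ergodic joining $\rho$ of $T^f$ with $(\psi_t)$ whose fibers over $T^f$ have $k<\infty$ points.

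By invariance and Fubini's theorem, $(\psi_{-s})_*\rho_{(x,s)}$ is almost surely independent of $s$. Write its set of atoms as $\cZ(x)=\{\zeta_1(x),\dots,\zeta_k(x)\}$, with each $\zeta_i$ Borel. Then
\begin{equation}\label{e:equiv}
\psi_{-s}z\in\cZ(x)\quad\text{for $\rho$-a.e. }((x,s),z),\qquad
\cZ(Tx)=\psi_{f(x)}\cZ(x)\quad\text{for $\mu$-a.e. }x.
\end{equation}
In particular, an invariant set of full $\nu$-measure contains $\cZ(x)$ for $\mu$-almost every $x$. This applies to the set of points which are not fixed by $(\psi_t)$.

The following is a uniform form of the absence of partial rigidity. For von Neumann flows, the absence of partial rigidity was proved by Fr\k{a}czek and Lema\'nczyk, \cite{FL}.

\begin{proposition}\label{p:rigid}
Almost every point of $Z$ is non-periodic. For every $\eps>0$ there is $\theta>0$ such that
\begin{equation}\label{e:rigid}
\nu\{z:d(\psi_\tau z,z)\le\theta\}\le\eps\qquad\text{for all }|\tau|\ge1.
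\end{equation}
\end{proposition}

\begin{proof}
By invariance of $\nu$, it is enough to consider $\tau\ge1$. We first treat large $\tau$.

\step{Choice of constants.} By Lusin's theorem there are $M\ge1$ and a compact set $K\subset(0,1)$ with the following properties. The $\zeta_i$ are continuous on $K$, none of their values on $K$ is a fixed point, and the set $E=\{(x,s):x\in K,\ s\le M\}$ has $\mu^f(E)\ge1-\eps/4$.

The compact set
\[
Z_1=\{\psi_u\zeta_i(x):x\in K,\ |u|\le M,\ 1\le i\le k\}
\]
contains no fixed point. Hence there is $\sigma_0\in(0,1]$ such that $\psi_uz\ne z$ for $z\in Z_1$ and $0<|u|\le\sigma_0$. Let $\delta\in(0,\sigma_0)$ be so small that
\begin{equation}\label{e:delta0}
MC_\mu k^2\lceil2M/\sigma_0\rceil\,C_{M+1}\,\delta^{1/3}\le\eps/4.
\end{equation}
Choose $\theta_1>0$ such that
\begin{equation}\label{e:gap}
d(\psi_uz,z)>4\theta_1\qquad\text{for }z\in Z_1,\ \delta\le|u|\le\sigma_0.
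\end{equation}
Choose $\theta\in(0,\theta_1]$ such that $d(z,z')\le\theta$ implies $d(\psi_uz,\psi_uz')\le\theta_1$ for $|u|\le M$. Choose $n_1\ge n_0$ such that $d(\zeta_i(x),\zeta_i(x'))\le\theta$ for all $i$ whenever $x,x'\in K$ and $|x-x'|\le\ell_{n_1}$. Finally, choose $\tau_0\ge1$ with $\mu^f\{(x,s):f_{n_1}(x)\ge\tau_0-M\}\le\eps/4$.

\step{Large times.} Let $\tau\ge\tau_0$. Outside a set of $\rho$-measure at most $3\eps/4$, a point $((x,s),z)$ satisfies
\[
(x,s)\in E,\qquad T^f_\tau(x,s)=(T^nx,s')\in E,\qquad f_{n_1}(x)<\tau-M.
\]
Then $\sigma:=\tau-f_n(x)=s'-s$ lies in $[-M,M]$, and so $n>n_1$. By \eqref{e:equiv}, we have $z=\psi_s\zeta_i(x)$ and $\psi_\tau z=\psi_{s'}\zeta_{i'}(T^nx)$ for some $i,i'$. If moreover $d(\psi_\tau z,z)\le\theta$, then applying $\psi_{-s}$ gives
\begin{equation}\label{e:event}
x,T^nx\in K,\qquad\sigma=\tau-f_n(x)\in[-M,M],\qquad d\big(\psi_\sigma\zeta_{i'}(T^nx),\zeta_i(x)\big)\le\theta_1.
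\end{equation}
Let $A$ be the set of $x$ for which \eqref{e:event} holds with some $n>n_1$ and some $i,i'$. Since $\bar f\ge1$, the left side of \eqref{e:rigid} is at most $3\eps/4+MC_\mu|A|$.

Fix $n,i,i'$ and an $n$-cell $I$. Suppose that $x,\tilde x\in I$ satisfy \eqref{e:event}, with values $\sigma$ and $\tilde\sigma$. We have $|T^nx-T^n\tilde x|=|x-\tilde x|\le\ell_{n_1}$. Passing through the points $\zeta_i(x)$, $\zeta_i(\tilde x)$ and $\psi_{\tilde\sigma}\zeta_{i'}(T^n\tilde x)$, we obtain
\[
d\big(\psi_\sigma\zeta_{i'}(T^nx),\ \psi_{\tilde\sigma}\zeta_{i'}(T^nx)\big)\le\theta_1+\theta+\theta_1+\theta_1\le4\theta_1.
\]
By \eqref{e:gap}, $|\sigma-\tilde\sigma|\notin[\delta,\sigma_0]$. Therefore the values of $f_n$ at such points of $I$ are covered by $\lceil2M/\sigma_0\rceil$ intervals of length $\delta$, all contained in $[\tau-M-1,\tau+M+1]$. Lemma \ref{l:level} and \eqref{e:delta0} give $MC_\mu|A|\le\eps/4$. This proves \eqref{e:rigid} for $\tau\ge\tau_0$.

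\step{Bounded times.} If periodic points had positive measure, then by ergodicity almost all points would have the same period. Large multiples of that period would contradict what we have just proved, with $\eps=1/2$. So almost every $z$ is non-periodic, and thus $\min_{1\le\tau\le\tau_0}d(\psi_\tau z,z)>0$ almost everywhere. After decreasing $\theta$, we get \eqref{e:rigid} for $1\le\tau\le\tau_0$ as well.
\end{proof}

\section{Proof of Theorem A$^\prime$}\label{s:main}

We keep the notation of Section \ref{s:rigidity} and suppose, for a contradiction, that $(\psi_t)$ is of local rank one. Let $\beta$, $m_j$, $H_j$ be as in Definition \ref{d:rank}, and let $W_j$, $e_j$ be as in \eqref{e:error}. The index $j$ will be chosen after all the other constants. We drop it from the notation, and $o(1)$ refers to the limit $j\to\infty$.

We use Vitali's covering lemma in the following form. Every family of intervals of positive, bounded lengths has a countable disjoint subfamily such that each interval of the family meets a selected interval of at least half its length.

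\subsection{Preliminary constructions}

\step{Choice of constants.} Take $M\ge1$ with $\mu^f\{s>M\}\le\beta/20$, and put
\[
D=\frac{M}{\beta\bar f},\qquad\kappa=\frac1{8(k+1)},\qquad c_0=\frac1{64k(k+1)\bar f}.
\]
The remaining constants are chosen in the following order.
\begin{enumerate}
\item[(C1)] Proposition \ref{p:rigid} with $\eps=\beta c_0/2$ gives a number $\theta_0$. Choose $\theta_1>0$ such that $d(z,z')\le\theta_1$ implies $d(\psi_uz,\psi_uz')\le\theta_0/2$ for $0\le u\le1$.

\item[(C2)] Choose $\eta\in(0,1/4]$ such that $DC_\mu(8+2/c)\sqrt\eta\le\kappa/100$, and such that $d(\psi_uz,z)\le\theta_1/2$ for all $z\in Z$ and $|u|\le4\eta$.

\item[(C3)] Choose a compact set $K\subset(0,1)$ with $D(1-\mu(K))\le\kappa/100$, on which all the $\zeta_i$ are continuous and take only non-periodic values. This is possible by Proposition \ref{p:rigid}.

\item[(C4)] Choose $\delta\in(0,1)$ with $600k^3DC_\mu\,\delta/\eta<1/4$.

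\item[(C5)] Choose $\theta\in(0,\theta_1/6]$ with the following property. If $z\in\bigcup_i\zeta_i(K)$, $z'\in Z$ and $|\sigma|\le3$, and if both $z'$ and $\psi_\sigma z'$ are within $2\theta$ of $z$, then $|\sigma|\le\delta$. Such a $\theta$ exists, since otherwise compactness would give a periodic point in $\bigcup_i\zeta_i(K)$.

\item[(C6)] Choose $n_1\ge n_0$ such that $d(\zeta_i(x),\zeta_i(x'))\le\theta$ for all $i$ whenever $x,x'\in K$ and $|x-x'|\le\ell_{n_1}$.
\end{enumerate}
Put $N=\lfloor H/(8\bar f)\rfloor$. For large $j$ we have
\begin{equation}\label{e:N}
\frac{N}{4k(k+1)}\ge c_0H.
\end{equation}

\step{The orbit $W$ does not match its shifts.} For $|\tau|\ge1$, let
\[
U_\tau=\{u\in[0,H]:\ u+\tau\in[0,H],\ d(W(u+\tau),W(u))\le\theta_0/2\}.
\]
If $u\in U_\tau$ and $z\in Z$, then at least one of the inequalities
\[
d(\psi_uz,W(u))>\frac{\theta_0}4,\qquad d(\psi_{u+\tau}z,W(u+\tau))>\frac{\theta_0}4,\qquad d(\psi_\tau\psi_uz,\psi_uz)\le\theta_0
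\]
holds. Integrate over $u\in U_\tau$ and over $z$ with respect to $m$. By \eqref{e:error}, \eqref{e:tower} and (C1), we get $|U_\tau|/H\le8e/\theta_0+c_0/2$. Hence, for large $j$,
\begin{equation}\label{e:nomatch}
|U_\tau|<c_0H\qquad\text{for all }|\tau|\ge1.
\end{equation}

\step{Sampling a point of the tower.} Choose $t$ uniformly in $[0,H]$, and independently choose $z_0$ with law $m$. Then choose $(x,s)$ with law $\rho^{\psi_tz_0}$. Let $\PP$ be the law of the \emph{sample} $\omega=(t,z_0,x,s)$. By \eqref{e:tower}, the law of $((x,s),\psi_tz_0)$ is at most $\rho/\beta$. Therefore $\PP(s>M)\le1/20$, and for every Borel set $A$,
\begin{equation}\label{e:density}
\PP(x\in A,\ s\le M)\le D\mu(A)\le DC_\mu|A|.
\end{equation}

For $n\ge0$ define the \emph{height}
\[
h_n=t-s+f_n(x).
\]
By \eqref{e:equiv}, almost surely $\psi_{h_n}z_0=\zeta_{i_n}(T^nx)$ for some index $i_n$. We say that $n$ is \emph{tracked} if
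\begin{equation}\label{e:tracked}
T^nx\in K\qquad\text{and}\qquad d\big(\zeta_{i_n}(T^nx),W(h_n)\big)\le\theta.
\end{equation}
We say that $n$ is \emph{good} if $n_1\le n\le N$, $n$ is tracked, and $x$ is $(n,\eta)$-regular.

Let $\cG_0$ be the event that $s\le M$, $M\le t\le H/2$ and $f_N(x)\le H/4$. On $\cG_0$ we have
\begin{equation}\label{e:heights}
n\le h_n\le\tfrac34H\qquad\text{for }0\le n\le N,
\end{equation}
and the intervals $[h_n,h_n+1)$ are disjoint. Let $\cG\subset\cG_0$ be the event that, in addition, $0$ is tracked and at least $(1-\kappa)N$ integers are good.

\begin{lemma}\label{l:G}
For large $j$, $\PP(\cG)\ge1/4$.
\end{lemma}

\begin{proof}
Since $H/4\ge2\bar fN$, the ergodic theorem and \eqref{e:density} give $\PP(\cG_0)\ge\frac12-\frac1{20}-o(1)$.

Choose $\theta_2>0$ such that $d(z,z')\le\theta_2$ implies $d(\psi_uz,\psi_uz')\le\theta$ for $|u|\le M$. On $\cG_0$, the integer $0$ is tracked as soon as $x\in K$ and $d(\psi_tz_0,W(t))\le\theta_2$. By (C3), \eqref{e:density} and \eqref{e:error}, this fails with probability at most $\frac1{100}+o(1)$.

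Next we count the integers $n\in[n_1,N]$ which are not good. For each $n$, the probability that $\cG_0$ holds and $T^nx\notin K$ is at most $\kappa/100$. By Lemma \ref{l:regular} and (C2), the same bound holds for the failure of regularity. If the second condition in \eqref{e:tracked} fails, then $d(\psi_uz_0,W(u))>\theta_2$ for all $u\in[h_n,h_n+1)$. On $\cG_0$ these intervals are disjoint subsets of $[0,H]$, so the expected number of such $n$ is at most $He/\theta_2=o(N)$.

Thus, on $\cG_0$, the expected number of $n\in[1,N]$ which are not good is at most $\kappa N/50+o(N)$. Markov's inequality yields
\[
\PP(\cG)\ge\frac12-\frac1{20}-\frac1{100}-\frac1{50}-o(1)\ge\frac14.\qedhere
\]
\end{proof}

Fix $j$ so large that \eqref{e:N}, \eqref{e:nomatch} and Lemma \ref{l:G} hold, and that $H\ge8$.

\step{The median scale.} For $\omega\in\cG$, let $r(\omega)$ be the lower median of the numbers $r_n(x)$, as $n$ runs over the good integers. Then
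\begin{equation}\label{e:median}
\#\{n\text{ good}:r_n(x)\ge r(\omega)\}\ge\frac N4,\qquad
\#\{n\text{ good}:r_n(x)\le r(\omega)\}\ge\frac N4.
\end{equation}
Also $0<r(\omega)\le\ell_{n_1}/2$, and the interval of radius $r(\omega)$ about $x$ lies in $(0,1)$.

Given $\bar\omega\in\cG$, write $\bar x$ for its base point and $\bar r=r(\bar\omega)$. Define
\[
\cN(\bar\omega)=\{\omega\in\cG:\ |x-\bar x|\le\bar r,\ r(\omega)\le2\bar r\}.
\]
Below, primed quantities belong to a second sample $\omega'$.

\subsection{Nearby points of the tower}

The next lemma uses the first half of \eqref{e:median}.

\begin{lemma}\label{l:heights}
The initial heights $h_0$ of the samples in $\cN(\bar\omega)$ are covered by $k$ intervals of length $2$.
\end{lemma}

\begin{proof}
Otherwise $\cN(\bar\omega)$ contains $k+1$ samples whose initial heights are at mutual distance more than $1$. At least $N/4$ integers $n$ are good for $\bar\omega$ and satisfy $r_n(\bar x)\ge\bar r$. Of these, at least $N/4-(k+1)\kappa N=N/8$ are good for all the $k+1$ samples. For each such $n$, two of the samples have the same index $i_n$. Hence there is one pair $\omega,\omega'$ with $i_n=i_n'$ for at least
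\[
\frac{N/8}{\binom{k+1}2}=\frac N{4k(k+1)}\ge c_0H
\]
of these integers. Put $\tau=h_0'-h_0$, so that $|\tau|>1$.

Let $n$ be one of these integers. Both $x$ and $x'$ lie within $r_n(\bar x)$ of $\bar x$, hence in the $n$-cell of $\bar x$. Thus $|T^nx-T^nx'|=|x-x'|\le\ell_{n_1}$. By (C6) and \eqref{e:tracked},
\[
d(W(h_n),W(h_n'))\le3\theta\le\theta_1/2.
\]
By \eqref{e:linear} at the point $\bar x$,
\[
|h_n'-(h_n+\tau)|=|f_n(x')-f_n(x)|\le4\eta.
\]
So (C2) gives $d(W(h_n),W(h_n+\tau))\le\theta_1$. By (C1), $d(W(u),W(u+\tau))\le\theta_0/2$ for all $u\in[h_n,h_n+1)$. For such $u$, both $u$ and $u+\tau$ lie in $[0,H]$, by \eqref{e:heights} and $4\eta\le1$.

We have found at least $c_0H$ disjoint unit intervals in $U_\tau$. This contradicts \eqref{e:nomatch}.
\end{proof}

We now use the second half of \eqref{e:median}.

\begin{lemma}\label{l:porous}
For every $\bar\omega\in\cG$,
\[
\PP(\cN(\bar\omega))\le240k^3DC_\mu\,\frac\delta\eta\,\bar r.
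\]
\end{lemma}

\begin{proof}
By Lemma \ref{l:heights}, we can split $\cN(\bar\omega)$ into at most $k^2$ classes, so that in each class $i_0$ is constant and $h_0$ ranges in an interval of length $2$. Fix such a class $\cC$.

\step{The initial height is constant up to $\delta$.} Let $\omega,\omega'\in\cC$. The integer $0$ is tracked for both, and $|x-x'|\le\ell_{n_1}$. By (C6) and \eqref{e:tracked}, the points $W(h_0)$ and $W(h_0')$ are within $2\theta$ of $\zeta_{i_0}(x)$. Since $W(h_0')=\psi_{h_0'-h_0}W(h_0)$, property (C5) gives
\begin{equation}\label{e:h0}
|h_0-h_0'|\le\delta.
\end{equation}

\step{Porosity at a fixed time.} For $1\le n\le N$ and $1\le i\le k$, put
\[
\cC_{n,i}=\{\omega\in\cC:\ n\text{ is good},\ r_n(x)\le2\bar r,\ i_n=i\}.
\]
Let $Y$ be the set of base points of the samples in $\cC_{n,i}$. We claim that
\begin{equation}\label{e:porous}
x,x'\in Y,\quad|x'-x|\le r_n(x)\qquad\Longrightarrow\qquad|x'-x|\le\frac{4\delta}\eta\,r_n(x).
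\end{equation}
Indeed, take samples $\omega,\omega'\in\cC_{n,i}$ over $x$ and $x'$. By \eqref{e:h0} and \eqref{e:linear}, we have $|h_n-h_n'|\le\delta+2\eta\le3$. The points $x$ and $x'$ lie in the same $n$-cell. So, by (C6) and \eqref{e:tracked}, both $W(h_n)$ and $W(h_n')$ are within $2\theta$ of $\zeta_i(T^nx)$. Now (C5) gives $|h_n-h_n'|\le\delta$. Together with \eqref{e:h0}, this yields $|f_n(x)-f_n(x')|\le2\delta$. The lower bound in \eqref{e:linear} proves \eqref{e:porous}.

\step{Counting.} Apply Vitali's lemma to the intervals of radius $r_n(x)/5$ about the points $x\in Y$. We obtain points $x_l\in Y$ such that the intervals of radius $r_n(x_l)/5$ about them are disjoint, while those of radius $r_n(x_l)$ cover $Y$. The disjoint intervals lie within $7\bar r/5$ of $\bar x$, so $\sum_lr_n(x_l)\le7\bar r$. By \eqref{e:porous}, $Y$ is covered by intervals of total length at most
\[
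\frac{8\delta}\eta\sum_lr_n(x_l)\le60\,\frac\delta\eta\,\bar r.
\]
Hence \eqref{e:density} gives $\PP(\cC_{n,i})\le60DC_\mu(\delta/\eta)\bar r$.

Every $\omega\in\cC$ has $r(\omega)\le2\bar r$. By \eqref{e:median}, it therefore belongs to at least $N/4$ of the $kN$ sets $\cC_{n,i}$. Thus $\PP(\cC)\le240kDC_\mu(\delta/\eta)\bar r$. Summing over the classes proves the lemma.
\end{proof}

\subsection{End of the proof}

Apply Vitali's lemma to the intervals of radius $r(\omega)/5$ about $x$, for $\omega\in\cG$. Let $\omega_l$ be the selected samples, with base points $x_l$. The selected intervals are disjoint and lie in $(0,1)$, so $\sum_lr(\omega_l)\le5/2$. For every $\omega\in\cG$ there is $l$ with
\[
r(\omega)\le2r(\omega_l)\qquad\text{and}\qquad|x-x_l|\le\frac{r(\omega)+r(\omega_l)}5\le r(\omega_l).
\]
In other words, the sets $\cN(\omega_l)$ cover $\cG$. By Lemmas \ref{l:G} and \ref{l:porous},
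\[
\frac14\le\PP(\cG)\le240k^3DC_\mu\,\frac\delta\eta\sum_lr(\omega_l)\le600k^3DC_\mu\,\frac\delta\eta.
\]
This contradicts (C4), and Theorem A$^\prime$ is proved. \qed

\appendix

\section{Proof of Proposition \ref{p:mixing}}\label{a:mixing}

We take continuous models of both flows on compact metric spaces. Let $\rho\ne\mu\otimes\nu$ be an ergodic joining. A mixing flow is disjoint from every periodic flow, so almost every point of $Z$ is non-periodic.

Since $\rho$ is not the product, there is a continuous $F:X\to[-1,1]$ with $\int F\,d\mu=0$ for which
\[
G(z)=\int F\,d\rho^z\qquad\text{satisfies}\qquad\gamma:=\int G^2\,d\nu>0.
\]
Let $\beta$, $m$, $H$, $W$ be as in Definition \ref{d:rank} and \eqref{e:error}, with the index $j$ omitted as before. Put $v(t)=\int G\circ\psi_t\,dm$.

\step{Two points of the tower over the same point of $X$.} Let $P$ be the law of $(t,z,p)$, where $t$ is uniform in $[0,H]$, then $z$ has law $(\psi_t)_*m$, and then $p$ has law $\rho^z$. The law of $(p,z)$ is at most $\rho/\beta$. So we can write $P=\int P_p\otimes\delta_p\,d\mu(p)$, where $P_p$ is a measure on $[0,H]\times Z$ whose projection to $Z$ is at most $\rho_p/\beta$. Define
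\[
\Lambda=\int P_p\otimes P_p\,d\mu(p),\qquad\lambda=\int\rho_p\otimes\rho_p\,d\mu(p).
\]
We denote the coordinates of $\Lambda$ by $(t,z,t',z')$ and put $\tau=t'-t$. The measure $\Lambda$ has the following properties.
\begin{enumerate}
\item[(a)] Each of its two marginals is at most $1/\beta$ times the law of $(t,z)$ under $P$. In particular, its total mass is at most $1/\beta$.
\item[(b)] Its projection to $(z,z')$ is at most $\lambda/\beta^2$.
\item[(c)] Given $\tau$, the variable $t$ is uniformly distributed on $J_\tau=[0,H]\cap[-\tau,H-\tau]$.
\end{enumerate}
The first two are immediate. For (c), note that the map $(t,z,p)\mapsto(t+u,\psi_uz,\phi_up)$ sends the restriction of $P$ to $\{t\le H-u\}$ onto its restriction to $\{t\ge u\}$. As $\mu$ is invariant, the projection of $\Lambda$ to $(t,t')$ is invariant under diagonal translations within $[0,H]^2$.

Let $\bar\nu$ be the left side of \eqref{e:tower}. Its density is bounded by $1/\beta$ and is asymptotically invariant. By ergodicity, this density converges weakly to $1$. The Cauchy--Schwarz inequality now gives
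\begin{align*}
\int G(z)G(z')\,d\Lambda&=\int\Big(\int G\,dP_p\Big)^2d\mu(p)\\
&\ge\Big(\int F(p)G(z)\,dP\Big)^2=\Big(\int G^2\,d\bar\nu\Big)^2=\gamma^2+o(1).
\end{align*}
By (a) and \eqref{e:mono}, we may replace $G(z)$ and $G(z')$ by $v(t)$ and $v(t')$ at a cost $o(1)$. Using (c), we get
\begin{equation}\label{e:lower}
\int Q(\tau)\,d\Lambda\ge\gamma^2+o(1),\qquad\text{where }Q(\tau)=\frac1{|J_\tau|}\int_{J_\tau}v(t)v(t+\tau)\,dt.
\end{equation}
Note that $|Q|\le1$ and that $Q$ is even.

\step{Large shifts do not contribute.} Put $a=\beta\gamma^2/8$. If $|\tau|>(1-a)H$, then $\min(t,t')\le aH$. By (a), this event has $\Lambda$-measure at most $2a/\beta=\gamma^2/4$.

We claim that there is $R$ such that, for all large $j$,
\begin{equation}\label{e:Q}
|Q(\tau)|\le\beta\gamma^2/4\qquad\text{whenever }R\le|\tau|\le(1-a)H.
\end{equation}
It suffices to show that $Q(\tau)\to0$ along any sequence with $j\to\infty$, $\tau\to\infty$ and $\tau\le(1-a)H$. Along such a sequence, write
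\[
\frac1{|J_\tau|}\int_{J_\tau}(\psi_t)_*m\,dt=g\,\nu.
\]
Since $|J_\tau|\ge aH$, we have $g\le1/(a\beta)$, and $g$ is asymptotically invariant in $L^1(\nu)$. By \eqref{e:mono},
\[
Q(\tau)=\int G(z)G(\psi_\tau z)g(z)\,d\nu+o(1)=\int F(\phi_\tau p)G(z)g(z)\,d\rho+o(1).
\]

Let $\xi$ be the image of $g(z)\rho$ under $\phi_\tau\times\mathrm{id}$. It is bounded by $(a\beta)^{-1}(\phi_\tau\times\mathrm{id})_*\rho$, and $(\phi_\tau\times\mathrm{id})_*\rho\to\mu\otimes\nu$ because $(\phi_t)$ is mixing. So every weak limit of $\xi$ is an invariant probability measure, absolutely continuous with respect to the ergodic measure $\mu\otimes\nu$. Hence $\xi\to\mu\otimes\nu$. The projections of $\xi$ to $Z$ have uniformly bounded densities, so we can approximate $G$ in $L^1(\nu)$ by continuous functions and conclude that
\[
Q(\tau)\to\int F\,d\mu\int G\,d\nu=0.
\]
This proves \eqref{e:Q}.

Combining these two estimates with \eqref{e:lower} and (a), we find that $\Lambda(|\tau|\le R)\ge\gamma^2/4$ for all large $j$.

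\step{The fibers are finite.} By (a) and \eqref{e:error}, the distances $d(z,W(t))$ and $d(z',W(t'))$ tend to zero in $\Lambda$-measure. Moreover, $W(t')=\psi_\tau W(t)$. Hence, for each $\theta>0$ and all large $j$, the event
\[
\min_{|u|\le R}d(z',\psi_uz)\le\theta
\]
has $\Lambda$-measure at least $\gamma^2/8$. By (b), it has $\lambda$-measure at least $\beta^2\gamma^2/8$. Letting $\theta\to0$, we see that $z$ and $z'$ lie on the same orbit with positive $\lambda$-probability.

The functions
\[
(p,z)\mapsto\rho_p\{\psi_uz:u\in\R\}\qquad\text{and}\qquad(p,z)\mapsto\rho_p\{\psi_uz:u>0\}
\]
are invariant, hence constant $\rho$-almost everywhere. We have just seen that the first constant is positive. So almost every $\rho_p$ is carried by finitely many orbits.

Identify one of these orbits with $\R$, and let $\chi$ be the restriction of $\rho_p$ to it. Then $u\mapsto\chi((u,\infty))$ is constant $\chi$-almost everywhere. This forces $\chi$ to be concentrated at one point. Indeed, otherwise there is $u_0$ such that $\chi$ charges both $(-\infty,u_0]$ and $(u_0,\infty)$. The function is at least $\chi((u_0,\infty))$ on the first set, and is strictly smaller $\chi$-almost everywhere on the second. Thus $\rho_p$ is finitely supported. \qed

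\begin{thebibliography}{99}

\bibitem{ChW} J. Chaika, A. Wright, {\em A smooth mixing flow on a surface with non-degenerate fixed points}, J. Amer. Math. Soc. 32 (2019), 81--117.

\bibitem{CFS} I. P. Cornfeld, S. V. Fomin, Ya. G. Sinai, {\em Ergodic Theory}, Springer, New York, 1982.

\bibitem{Fay} B. Fayad, {\em Rank one and mixing differentiable flows}, Invent. Math. 160 (2005), 305--340.

\bibitem{FFK} B. Fayad, G. Forni, A. Kanigowski, {\em Lebesgue spectrum of countable multiplicity for conservative flows on the torus}, J. Amer. Math. Soc. 34 (2021), 747--813.

\bibitem{Fer} S. Ferenczi, {\em Systems of finite rank}, Colloq. Math. 73 (1997), 35--65.

\bibitem{FKU} K. Fr\k{a}czek, A. Kanigowski, C. Ulcigrai, {\em Singularity of the spectrum of typical minimal smooth area-preserving flows in any genus}, arXiv:2505.13193.

\bibitem{FL} K. Fr\k{a}czek, M. Lema\'nczyk, {\em On mild mixing of special flows over irrational rotations under piecewise smooth functions}, Ergodic Theory Dynam. Systems 26 (2006), 719--738.

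\bibitem{JRR} \'E. Janvresse, T. de la Rue, V. Ryzhikov, {\em Around King's rank-one theorems: flows and $\mathbb Z^n$-actions}, arXiv:1108.2767.

\bibitem{Kan} A. Kanigowski, {\em Slow entropy for some smooth flows on surfaces}, Israel J. Math. 226 (2018); arXiv:1612.09364.

\bibitem{KOZ} A. Kanigowski, A. Okunev, R. Zelada, {\em Weak mixing for area preserving flows on surfaces}, arXiv:2602.15719.

\bibitem{KS} A. Kanigowski, A. V. Solomko, {\em On rank of von Neumann special flows}, Ergodic Theory Dynam. Systems 38 (2018); arXiv:1608.05596.

\bibitem{Kat} A. Katok, {\em Interval exchange transformations and some special flows are not mixing}, Israel J. Math. 35 (1980), 301--310.

\bibitem{King} J. King, {\em Joining-rank and the structure of finite rank mixing transformations}, J. Analyse Math. 51 (1988), 182--227.

\bibitem{KT} J. King, J.-P. Thouvenot, {\em A canonical structure theorem for finite joining-rank maps}, J. Analyse Math. 56 (1991), 211--230.

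\bibitem{Koch} A. V. Kochergin, {\em Mixing in special flows over a shifting of segments and in smooth flows on surfaces}, Mat. Sb. 96 (1975), 471--502.

\bibitem{Rav} D. Ravotti, {\em Quantitative mixing for locally Hamiltonian flows with saddle loops on compact surfaces}, Ann. Henri Poincar\'e 18 (2017), 3815--3861.

\bibitem{Ryz} V. V. Ryzhikov, {\em On local rank, joinings and asymptotic properties of measure-preserving actions}, arXiv:1205.7081.

\bibitem{SK} Ya. G. Sinai, K. M. Khanin, {\em Mixing for some classes of special flows over rotations of the circle}, Funct. Anal. Appl. 26 (1992), 155--169.

\bibitem{U07} C. Ulcigrai, {\em Mixing of asymmetric logarithmic suspension flows over interval exchange transformations}, Ergodic Theory Dynam. Systems 27 (2007), 991--1035.

\bibitem{U09} C. Ulcigrai, {\em Weak mixing for logarithmic flows over interval exchange transformations}, J. Mod. Dyn. 3 (2009), 35--49.

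\bibitem{U11} C. Ulcigrai, {\em Absence of mixing in area-preserving flows on surfaces}, Ann. of Math. 173 (2011), 1743--1778.

\end{thebibliography}

\end{document}
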